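\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Ind}{\operatorname{Index}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}

\title{Linear bounds for the total curvature and topology\\ of embedded CMC hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed Riemannian manifold of dimension $n+1\in\{4,5,6\}$, and let $M\subset X$ be a closed embedded hypersurface of constant mean curvature $H\in[0,H_0]$. We prove that $\Ind(M)+\Vol(M)$ is comparable to $\int_M(1+|A|^n)$, with constants that depend only on $X$ and $H_0$. Hence the sum of the Betti numbers of $M$, over any field, is at most $C(\Ind(M)+\Vol(M))$. When $X$ has positive Ricci curvature and $M$ is two-sided, it is at most $C\Ind(M)$. In these dimensions, the linear inequality conjectured by Schoen, Marques and Neves for the first Betti number therefore holds in every degree.
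\end{abstract}

\tableofcontents

\section{Introduction}

Throughout the paper, $X$ is a closed connected Riemannian manifold of dimension $n+1$. An {\it $H$-hypersurface} is a closed connected hypersurface $M\subset X$ whose shape operator $A=-\nabla N$ has constant trace $H\geq0$, where $N$ is a unit normal. When $H=0$, we allow $M$ to be one-sided. The second variation in the direction $\varphi N$ is
\[
Q(\varphi)=\int_M\left(|\nabla\varphi|^2-q\varphi^2\right),\qquad q=|A|^2+\Ric(N,N),
\]
and $\Ind(M)$ is the index of $Q$ on sections of the normal bundle. An open subset of $M$ is {\it unstable} if it supports a section on which $Q$ is negative.

For $n=2$, Meeks and P\'erez~\cite{MP} showed that the large curvature of a surface of index at most $I$ is confined to at most $I$ unstable regions, whose geometry and topology are controlled by $I$. Their constants depend on $I$. Our aim is a description of this type in higher dimensions in which no constant depends on the index or on the volume of $M$. We show that unstable regions are numerous enough to pay for all of the curvature of $M$ at a fixed rate.

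\begin{definition}
{\rm Given $H_0\geq0$, let $\Lambda=\Lambda(X,H_0)$ be the set of smooth hypersurfaces $M\subset X$ such that:
\begin{enumerate}[({A}1)]
\item $M$ is closed, connected and embedded.
\item $M$ has constant mean curvature $H\in[0,H_0]$.
\end{enumerate}}
\end{definition}

\begin{theorem}[Structure Theorem for embedded $H$-hypersurfaces]\label{main}
Suppose $3\leq n\leq5$. There is a constant $C=C(X,H_0)$ with the following property. Every $M\in\Lambda$ contains pairwise disjoint open sets $\Delta_1,\ldots,\Delta_k$, $k\geq0$, with associated points $p_i\in X$ and radii $r_i>0$, such that:
\begin{enumerate}
\item \underline{Each region has a single scale:} $\Delta_i\subset B_X(p_i,r_i)$, and $1/r_i\leq|A|\leq C/r_i$ on $\Delta_i$.
\item \underline{Each region is unstable:} in particular, $k\leq\Ind(M)$.
\item \underline{The regions account for the total curvature:}
\[
\int_M(1+|A|^n)\leq C\,(k+\Vol(M)).
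\]
\end{enumerate}
In addition, $M$ satisfies the following global estimates.
\begin{enumerate}[A.]
\item \underline{Index and total curvature:}
\[
C^{-1}\int_M(1+|A|^n)\leq\Ind(M)+\Vol(M)\leq C\int_M(1+|A|^n).
\]
\item \underline{Topology:} $M$ has a Morse function with at most $C(\Ind(M)+\Vol(M))$ critical points. Consequently, for every field $\mathbb F$,
\[
\sum_{i=0}^n b_i(M;\mathbb F)\leq C\,(\Ind(M)+\Vol(M)).
\]
\item \underline{Positive curvature:} if $\Ric+H^2/n\geq\kappa>0$ on $X$, then the volume term can be dropped. That is, for some $C'=C'(X,H_0,\kappa)$,
\[
\int_M(1+|A|^n)+\sum_{i=0}^n b_i(M;\mathbb F)\leq C'\,(1+\Ind(M)).
\]
If $M$ is two-sided, then $1+\Ind(M)$ may be replaced by $\Ind(M)$.
\end{enumerate}
\end{theorem}

The volume term in item B is needed for a general metric. There are closed $3$-manifolds containing stable minimal surfaces of unbounded genus (see the introduction of~\cite{So}), and one can take products with a sphere or a circle. Also, total curvature cannot be replaced by topology in the upper bound of item A, as Hsiang's minimal hyperspheres show (see again~\cite{So}).

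The proof has three ingredients. In Section~\ref{sec:simons} we show that for $n\leq5$, the function $f=(1+|A|^2)^{(n-2)/4}$ satisfies $Q(f)\leq-c\int_M|A|^n+C\Vol(M)$ with $c>0$. In Section~\ref{sec:proof} we cut $f$ into pieces. Each piece is supported where $|A|$ has a given order of magnitude, and inside an ambient ball of the corresponding radius. A piece may be spread over arbitrarily many sheets of $M$, so a few pieces might seem able to carry all of the negative energy. Section~\ref{sec:thin} excludes this: closely spaced sheets are almost stable, while widely spaced sheets have bounded volume. Each piece thus carries only a bounded amount of negative energy, up to a small relative error, and so many pieces must be unstable. Section~\ref{sec:minmax} contains an application to min-max hypersurfaces, and the Appendix states the quoted results used for items A and B.

No compactness argument is used. In particular, we do not use the stable Bernstein theorem, which is now known for $n\leq6$ (see~\cite{HLW}). Our method does not reach $n=6$, nor does it apply to immersions; see Question~\ref{ques}.

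Under simultaneous bounds on index and volume, bounds on topology and total curvature for $n\leq6$ are due to Chodosh, Ketover and Maximo~\cite{CKM} and to Buzano and Sharp~\cite{BS}. Song~\cite{So} proved that $\sum b_i(M)\leq C_V(1+\Ind(M))$ for embedded minimal hypersurfaces of volume at most $V$, with a non-explicit dependence on $V$ when $n\geq3$. For surfaces he conjectured a bound that is linear in index plus area, and Caniato~\cite{Ca} recently proved it. Item B is the corresponding statement for $3\leq n\leq5$. The conjecture of Schoen, Marques and Neves asserts that $b_1(M;\R)\leq C\Ind(M)$ when $\Ric>0$. Savo~\cite{Sa} and Ambrozio, Carlotto and Sharp~\cite{ACS} verified it for special ambient metrics using harmonic $1$-forms, and \cite{Ca} treats surfaces. Item C applies to every metric of positive Ricci curvature, in every degree and over every field.

Several ideas below come from earlier work. The use of powers of $|A|$ as test functions, and the resulting restriction $n\leq5$, are from Schoen, Simon and Yau~\cite{SSY}. Differential inequalities for the inscribed radius are due to Andrews~\cite{An} and Brendle~\cite{Br}. Lemma~\ref{pointwise} is a variant of these, designed to recover the Jacobi operator when the radius is small. Proposition~\ref{thin} is a quantitative form of the stability of limit leaves~\cite{MPR}. Counting disjoint unstable domains, and separating sheeted from non-sheeted regions, both appear in~\cite{So}. The partition of unity in Section~\ref{sec:proof} is the IMS localization of spectral theory.

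\section{The Simons inequality at the scale-invariant exponent}\label{sec:simons}

Fix $M\in\Lambda$. If $M$ is one-sided, all functions are lifted to its two-sided cover and all integrals are taken there. This only multiplies the integrals by $2$, and it allows us to regard $N$ as globally defined. Unless otherwise indicated, $C$ and the constants in $O(\cdot)$ depend only on $X$ and $H_0$. Set
\[
a=\sqrt{1+|A|^2},\qquad f=a^{(n-2)/2},\qquad E=\int_M a^n .
\]
Note that $\Vol(M)\leq E$ and that $E$ is comparable to $\int_M(1+|A|^n)$.

\begin{lemma}\label{simons}
If $3\leq n\leq5$, then
\begin{equation}\label{eq:simons}
\int_M|\nabla f|^2\leq0.95\,E+C\Vol(M),\qquad \int_M a^{n-4}|\nabla A|^2\leq CE.
\end{equation}
\end{lemma}

\begin{proof}
Since $H$ is constant, the Simons identity reads
\[
\Delta A=HA^2-|A|^2A+\mathrm{Rm}*A+\nabla \mathrm{Rm},
\]
where the last two terms denote contractions of the ambient curvature tensor and of its derivative. Hence
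\[
\tfrac12\Delta a^2\geq|\nabla A|^2-a^4-Ca^3 .
\]
Multiplying by $a^{n-4}$ and integrating by parts gives
\begin{equation}\label{eq:int}
\int_M a^{n-4}\left(|\nabla A|^2+(n-4)|\nabla a|^2\right)\leq E+C\int_M a^{n-1}.
\end{equation}

We next recall the Kato inequality of~\cite{SSY}. By the Codazzi equation, $\nabla A=T+O(1)$, where $T$ is totally symmetric and trace-free. In a basis that diagonalizes $A$, the Cauchy--Schwarz inequality gives
\[
\sum_l\langle A,T_{\cdot\cdot l}\rangle^2\leq|A|^2\sum_{i,l}T_{iil}^2 .
\]
Moreover,
\[
|T|^2\geq\sum_lT_{lll}^2+3\sum_{i\neq l}T_{iil}^2,\qquad T_{lll}^2\leq(n-1)\sum_{i:\,i\neq l}T_{iil}^2,
\]
and so $|T|^2\geq\frac{n+2}{n}\sum_{i,l}T_{iil}^2$. Since $a\nabla_la=\langle A,\nabla_lA\rangle$, for each $\ve>0$ we obtain
\[
|\nabla A|^2\geq\left(\tfrac{n+2}{n}-\ve\right)|\nabla a|^2-C_\ve .
\]
Insert this in \eqref{eq:int} and use $a^{n-1}\leq\ve a^n+C_\ve$. The result is
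\begin{equation}\label{eq:grad}
\left(\frac{(n-1)(n-2)}{n}-\ve\right)\int_M a^{n-4}|\nabla a|^2\leq(1+C\ve)E+C_\ve\Vol(M).
\end{equation}
Now $|\nabla f|^2=\frac{(n-2)^2}{4}a^{n-4}|\nabla a|^2$, and
\[
\frac{(n-2)^2}{4}\cdot\frac{n}{(n-1)(n-2)}=\frac{n(n-2)}{4(n-1)}\leq\frac{15}{16}<0.95 .
\]
A small fixed $\ve$ gives the first inequality in \eqref{eq:simons}. The second follows from \eqref{eq:int} and \eqref{eq:grad}.
\end{proof}

\section{Closely spaced sheets are almost stable}\label{sec:thin}

This section is valid in every dimension. For $x\in M$ let $\gamma_x(t)=\exp_x(tN(x))$, and define the {\it inscribed radius}
\[
\rho(x)=\sup\{t>0\mid d_X(\gamma_x(t),M)=t\}.
\]
When $H>0$, it is measured on the side toward which the mean curvature vector points. We use the standard properties of the cut locus of a closed embedded submanifold:
\begin{enumerate}[(B1)]
\item $\rho$ is positive and continuous.
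\item The map $(x,t)\mapsto\gamma_x(t)$ is injective on $\{0<t<\rho(x)\}$.
\item If $\gamma_x(\rho(x))$ is not a focal point along $\gamma_x$, then it is joined to $M$ by a second segment of length $\rho(x)$.
\end{enumerate}

Fix $s\in(0,1]$ and $c\in(0,c_0]$, where $c_0=c_0(X)$ is sufficiently small, and put
\[
U=\{x\in M\mid a(x)<1/s\}.
\]
The constants in this section are independent of $s$ and $c$. For $x\in U$ and $v\in T_xM$, consider the Jacobi field $J$ along $\gamma_x$ with $J(0)=v$ and $J'(0)=-Av$. In a parallel frame, for $|v|\leq2$ and $0\leq t\leq2cs$,
\begin{equation}\label{eq:jacobi}
J(t)=v-tAv+O(t^2),\qquad J'(t)=-Av-t\,R(v,N)N+O(t^2a).
\end{equation}
Here $R$ is the curvature tensor of $X$, and $a$ is evaluated at $x$. Since $ta\leq2c$, there are no focal points in this range, and the normal exponential map has Jacobian at least $1/2$ there.

\subsection{The volume of widely spaced sheets}

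\begin{lemma}\label{thick}
For every $p\in X$ and $r>0$,
\[
\Vol\left(U\cap\{\rho\geq cs\}\cap B_X(p,r)\right)\leq\frac{2}{cs}\Vol\left(B_X(p,r+cs)\right).
\]
\end{lemma}

\begin{proof}
Take the product of the set on the left with $(0,cs)$. The map $(x,t)\mapsto\gamma_x(t)$ sends this product into $B_X(p,r+cs)$. It is injective there by (B2), and its Jacobian is at least $1/2$.
\end{proof}

\subsection{A differential inequality for the inscribed radius}

In the next lemma nothing is assumed about the curvature of the sheet of $M$ that lies across the gap from $x$. Only its mean curvature is used.

\begin{lemma}\label{pointwise}
The function $\rho$ is locally semiconcave on the open set $W=U\cap\{\rho<2cs\}$. At every point of $W$ where $\rho$ is twice differentiable,
\begin{equation}\label{eq:pointwise}
\left\langle(I+2\rho A)^2,\nabla^2\rho\right\rangle+q\rho\leq C\left(a|\nabla\rho|^2+\rho(1+|\nabla A|)|\nabla\rho|+\rho^2a^3\right).
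\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in W$, and write $t=\rho(x)$ and $z=\gamma_x(t)$. By (B3) there is a second unit speed segment $\eta\colon[0,t]\to X$ from some $y\in M$ to $z$. It is orthogonal to $M$ at $y$. The vectors $e_1=\gamma_x'(t)$ and $e_2=\eta'(t)$ are distinct, so we can write
\[
e_2=-\cos\theta\,e_1+\sin\theta\,\xi,\qquad\theta\in[0,\pi),\quad\xi\perp e_1,\quad|\xi|=1 .
\]

\smallskip\noindent{\bf Step 1: Support functions.}
Let $Y$ be a smooth map from a neighborhood of $x$ into $M$ with $Y(x)=y$. The derivative of $\tau\mapsto d_X(\gamma_x(\tau),y)-\tau$ at $\tau=t$ equals $\langle e_1,e_2\rangle-1<0$. By the implicit function theorem, the equation
\begin{equation}\label{eq:psi}
d_X\left(\gamma_{x'}(\psi(x')),Y(x')\right)=\psi(x'),\qquad\psi(x)=t,
\end{equation}
defines a smooth function $\psi$ near $x$. For $\tau$ slightly larger than $\psi(x')$, the point $\gamma_{x'}(\tau)$ is at distance less than $\tau$ from $M$. Therefore $\rho\leq\psi$, with equality at $x$.

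When $x$ ranges over a compact subset of $W$, the vector $e_2$ stays away from $e_1$, because the normal exponential map is a local diffeomorphism at $(x,t)$. Taking $Y$ constant, we obtain upper support functions for $\rho$ with locally uniform $C^2$ bounds. This proves semiconcavity.

At a point of twice differentiability, $\nabla\rho=\nabla\psi$ and $\nabla^2\rho\leq\nabla^2\psi$. It thus suffices to prove \eqref{eq:pointwise} for $\psi$ at $x$, for one choice of $Y$.

\smallskip\noindent{\bf Step 2: First derivatives and the choice of $Y$.}
Let $x(\sigma)$ be the geodesic of $M$ with $x(0)=x$ and initial velocity $v$. Dots denote derivatives in $\sigma$ at $\sigma=0$, covariant in $X$ where appropriate. The curve $Z(\sigma)=\gamma_{x(\sigma)}(\psi(x(\sigma)))$ has velocity
\[
\dot Z=J(t)+\dot\psi\,e_1 .
\]
The first variation of \eqref{eq:psi} gives $\dot\psi=\langle e_2,\dot Z\rangle$, which can be written as
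\[
\dot\psi=m\,\langle\xi,J(t)\rangle,\qquad m:=\tan(\theta/2).
\]
By \eqref{eq:jacobi}, $m$ is comparable to $|\nabla\psi|(x)$.

Let $S$ be the reflection of $T_zX$ that exchanges $e_1$ and $e_2$. Since $\langle e_1,\dot Z\rangle=\langle e_2,\dot Z\rangle$, the reflection fixes $\dot Z$. Hence the component of $\dot Z$ orthogonal to $e_2$ is $SJ(t)$.

Choose an orthonormal basis $b_1,\ldots,b_n$ of $T_xM$ with $Ab_i=\lambda_ib_i$, and extend it by parallel transport along $\gamma_x$. Transporting the vectors $Sb_i$ back along $\eta$ gives an orthonormal basis $w_1,\ldots,w_n$ of $T_yM$. Put
\[
v_i=(1+2t\lambda_i)b_i .
\]
Let $Y$ be the map that is linear in normal coordinates of $M$ at $x$ and $y$ and that sends $v_i$ to $w_i$. A subscript $i$ will refer to the choice $v=v_i$. Then
\[
\sum_i\ddot\psi_i=\left\langle(I+2tA)^2,\nabla^2\psi\right\rangle,\qquad J_i(t)=(1+t\lambda_i)b_i+O(t^2a^2).
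\]

\smallskip\noindent{\bf Step 3: The second variation along $\eta$.}
Let $W_i$ be the normal field along $\eta$ that is affine in a parallel frame and joins $w_i$ to $SJ_i(t)$. The segment $\eta$ is short, so Jacobi fields minimize its index form $\mathcal I$ among fields with the same boundary values. The second variation of \eqref{eq:psi} therefore gives
\begin{equation}\label{eq:second}
\ddot\psi_i\leq\mathcal I(W_i)+\langle e_2,\ddot Z_i\rangle-\langle\eta'(0),\ddot Y_i\rangle .
\end{equation}
We have $|W_i'|=|\lambda_i|+O(ta^2)$, and $W_i=w_i+O(ta)$ in the parallel frame. Thus
\begin{equation}\label{eq:indexform}
\sum_i\mathcal I(W_i)=t|A|^2-t\Ric(e_2,e_2)+O(t^2a^3).
\end{equation}
The curves $Y(x(\sigma))$ are geodesics of $M$ whose initial velocities $w_i$ are orthonormal. Hence $\sum_i\langle\eta'(0),\ddot Y_i\rangle=\pm H$, and in either case
\begin{equation}\label{eq:mean}
-\sum_i\langle\eta'(0),\ddot Y_i\rangle\leq H.
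\end{equation}

\smallskip\noindent{\bf Step 4: The acceleration of $Z$.}
Let $P(\tau)$ be the acceleration of the curve $\sigma\mapsto\gamma_{x(\sigma)}(\tau)$ at $\sigma=0$. Then
\[
\ddot Z=P(t)+2\dot\psi\,J'(t)+\ddot\psi\,e_1 .
\]
These curves are orthogonal to the normal geodesics, so $\langle P(t),e_1\rangle=-\langle J(t),J'(t)\rangle$. By \eqref{eq:jacobi},
\begin{align}
\sum_i\langle P_i(t),e_1\rangle
&=\sum_i(1+2t\lambda_i)^2\left(\lambda_i-t\lambda_i^2+t\langle R(b_i,N)N,b_i\rangle\right)+O(t^2a)\nonumber\\
&=H+3t|A|^2+t\Ric(N,N)+O(t^2a^3).\label{eq:accel}
\end{align}
The component $P^\perp$ orthogonal to $\gamma_x'$ satisfies
\[
P^\perp(0)=0,\qquad(P^\perp)'(0)=-(\nabla_vA)v+O(1).
\]
Differentiating the Jacobi equation in $\sigma$ shows that $P^\perp$ solves the Jacobi equation with a right-hand side of size $O(|J|^2+|J||J'|)=O(a)$. Therefore
\[
|P^\perp(t)|\leq Ct(1+|\nabla A|).
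\]
Also $J'(t)\perp e_1$, $|J'(t)|\leq Ca$ and $|\dot\psi|\leq Cm$. Altogether,
\begin{equation}\label{eq:Z}
\langle e_2,\ddot Z_i\rangle=-\cos\theta\left(\ddot\psi_i+\langle P_i(t),e_1\rangle\right)+O\left(\sin\theta\,\big(t(1+|\nabla A|)+ma\big)\right).
\end{equation}

\smallskip\noindent{\bf Step 5: Conclusion.}
Sum \eqref{eq:second} over $i$ and use \eqref{eq:indexform}--\eqref{eq:Z}. Note that $\Ric(e_2,e_2)=\Ric(N,N)+O(\sin\theta+t)$ and that $H+3t|A|^2+t\Ric(N,N)=O(a)$. We obtain
\[
(1+\cos\theta)\sum_i\ddot\psi_i\leq-2tq+C\left((1-\cos\theta)a+t^2a^3+\sin\theta\,\big(t(1+|\nabla A|)+ma\big)\right).
\]
Now multiply by $(1+m^2)/2$, using
\[
1+\cos\theta=\frac{2}{1+m^2},\qquad1-\cos\theta=\frac{2m^2}{1+m^2},\qquad\sin\theta=\frac{2m}{1+m^2}.
\]
Since $t|q|+t^2a^3\leq Ca$, this gives
\[
\sum_i\ddot\psi_i\leq-tq+C\left(am^2+t(1+|\nabla A|)m+t^2a^3\right),
\]
which is \eqref{eq:pointwise} for $\psi$.
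\end{proof}

\subsection{The stability inequality on closely spaced sheets}

\begin{proposition}\label{thin}
Every Lipschitz function $\varphi$ with compact support in $U$ satisfies
\[
\int_{\{\rho<cs\}}q\varphi^2\leq(1+Cc)\int_M|\nabla\varphi|^2+Cc\int_M\left(s^2|\nabla A|^2+a^2\right)\varphi^2 .
\]
\end{proposition}

\begin{proof}
Define
\[
u=\min\{\rho,cs\},\qquad w=\nabla u/u,\qquad B=(I+2uA)^2 .
\]
On $U$ we have $ua\leq c$ and $u\leq cs\leq c$. Hence
\begin{equation}\label{eq:B}
B=I+O(c),\qquad|\dv B|\leq C(a|\nabla u|+u|\nabla A|)\leq Cc\,(|w|+s|\nabla A|).
\end{equation}

By Lemma~\ref{pointwise}, $u$ is locally semiconcave on $U$. It is therefore locally Lipschitz and twice differentiable almost everywhere, and the singular part of its distributional Hessian is nonpositive. Points of $\{\rho\geq cs\}$ are maxima of $u$, so $\nabla^2u\leq0$ almost everywhere on that set. Dividing \eqref{eq:pointwise} by $u$, we find that almost everywhere on $U$,
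\[
u^{-1}\langle B,\nabla^2u\rangle\leq-q\,\mathbf 1_{\{\rho<cs\}}+Cc\left(|w|^2+s^2|\nabla A|^2+a^2\right).
\]

Multiply by $\varphi^2$ and integrate. Since $B$ is positive definite, the singular part of the Hessian has the favorable sign. Integration by parts bounds the integral of the left-hand side from below by
\[
\int_M\left(\varphi^2B(w,w)-2\varphi\,B(w,\nabla\varphi)-\varphi^2\langle w,\dv B\rangle\right).
\]
Using \eqref{eq:B}, we arrive at
\[
\int_{\{\rho<cs\}}q\varphi^2\leq\int_M\left(2(1+Cc)|\varphi||w||\nabla\varphi|-(1-Cc)\varphi^2|w|^2\right)+Cc\int_M\left(s^2|\nabla A|^2+a^2\right)\varphi^2 .
\]
Completing the square in $|\varphi||w|$ finishes the proof.
\end{proof}

\section{The proof of Structure Theorem~\ref{main}}\label{sec:proof}

From now on $3\leq n\leq5$. We will choose $L\geq1$ and $D\geq2$ large, and then $c$ small, all depending only on $X$ and $H_0$.

\subsection{Localization in scale and in space}

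Fix a smooth function $\chi$ with compact support in $(-1,1)$ such that $\sum_{j\in\mathbb Z}\chi(\tau-j)^2=1$ for all $\tau$. For $j\geq0$ define
\[
\chi_j=\chi\left(\frac{\log a}{L}-j\right),\qquad s_j=e^{-(j+1)L},\qquad\varrho_j=D\,e^{-(j-1)L}.
\]
Then $\sum_{j\geq0}\chi_j^2=1$ on $M$, and
\begin{equation}\label{eq:window}
\frac{D}{\varrho_j}<a<\frac1{s_j}\quad\text{on the support of }\chi_j,\qquad\frac{\varrho_j}{s_j}=De^{2L}.
\end{equation}

Choose $r_X\in(0,1]$ such that the exponential map is a $2$-bilipschitz diffeomorphism on every ball of radius $4r_X$. Let $j_0$ be the least $j\geq0$ with $\varrho_j\leq r_X$.

For $j\geq j_0$, take a maximal $\varrho_j/2$-separated set $\{p_{j,l}\}_l\subset X$. Take smooth functions $\eta_{j,l}$ supported in $B_X(p_{j,l},\varrho_j)$ with
\[
\sum_l\eta_{j,l}^2=1,\qquad\sum_l|\nabla\eta_{j,l}|^2\leq C\varrho_j^{-2}.
\]
For $j<j_0$, use the single function $\eta_{j,1}=1$.

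We call the functions
\[
\varphi_{j,l}=f\chi_j\eta_{j,l}
\]
{\it pieces}. Only finitely many are nonzero, and $\sum\varphi_{j,l}^2=f^2$. Differentiating the partitions of unity shows that all cross terms cancel in the sum of the squared gradients:
\[
\sum_{j,l}|\nabla\varphi_{j,l}|^2=|\nabla f|^2+f^2\sum_j|\nabla\chi_j|^2+f^2\sum_j\chi_j^2\sum_l|\nabla\eta_{j,l}|^2 .
\]
The second term on the right is at most $CL^{-2}f^2|\nabla\log a|^2\leq CL^{-2}|\nabla f|^2$. This is the point at which the scale invariance of $f$ is used. By \eqref{eq:window}, the third term is at most $CD^{-2}a^n$. By Lemma~\ref{simons}, we can therefore fix $L$ and $D$ so that
\begin{equation}\label{eq:energy}
\sum_{j,l}\int_M|\nabla\varphi_{j,l}|^2\leq0.96\,E+C\Vol(M).
\end{equation}
On the other hand, $q\geq a^2-C$, and so
\begin{equation}\label{eq:potential}
\sum_{j,l}\int_Mq\varphi_{j,l}^2=\int_Mqf^2\geq0.99\,E-C\Vol(M).
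\end{equation}

\subsection{Proofs of items 1, 2 and 3}

We estimate the left-hand side of \eqref{eq:potential} by sorting the pieces into three classes.

\begin{enumerate}[(C1)]
\item {\it Pieces with $j<j_0$.} On their supports $a$ is bounded by a constant. Together they contribute at most $C\Vol(M)$.

\item {\it Pieces with $j\geq j_0$ and $Q(\varphi_{j,l})\geq0$.} Each contributes at most $\int_M|\nabla\varphi_{j,l}|^2$.

\item {\it Pieces with $j\geq j_0$ and $Q(\varphi_{j,l})<0$.} Let $K$ be the number of these pieces, and let $\varphi=\varphi_{j,l}$ be one of them. We apply Section~\ref{sec:thin} with $s=s_j$.

We have $|q|\varphi^2\leq Ca^n\leq Cs_j^{-n}$ on the support of $\varphi$. Lemma~\ref{thick} and \eqref{eq:window} give
\[
\int_{\{\rho\geq cs_j\}}q\varphi^2\leq Cs_j^{-n}\,\frac{(\varrho_j+cs_j)^{n+1}}{cs_j}\leq\frac Cc .
\]
This bound does not depend on the number of sheets of $M$ in the ball. Since $s_j<1/a$ on the support of $\varphi$, Proposition~\ref{thin} then yields
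\[
\int_Mq\varphi^2\leq(1+Cc)\int_M|\nabla\varphi|^2+Cc\int_M\left(a^{-2}|\nabla A|^2+a^2\right)\varphi^2+\frac Cc .
\]
\end{enumerate}

Add these estimates. Because $\sum\varphi_{j,l}^2=a^{n-2}$, the middle terms in (C3) sum to at most
\[
Cc\int_M\left(a^{n-4}|\nabla A|^2+a^n\right)\leq CcE,
\]
by Lemma~\ref{simons}. Combining with \eqref{eq:energy} and \eqref{eq:potential}, we get
\[
0.99\,E\leq(0.96+Cc)\,E+C\Vol(M)+\frac Cc\,K .
\]
Fix $c$ with $Cc\leq0.01$. Then
\begin{equation}\label{eq:count}
E\leq C\,(K+\Vol(M)).
\end{equation}

The supports of $\varphi_{j,l}$ and $\varphi_{j',l'}$ can meet only if $|j-j'|\leq1$ and the corresponding ambient balls meet. For $j,j'\geq j_0$, the radii of these balls differ by a factor at most $e^L$, and the centers of each generation are separated. So each piece in class (C3) meets at most $C$ others in that class. A greedy selection produces $k\geq K/(C+1)$ pieces in class (C3) with pairwise disjoint supports.

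For the $i$-th selected piece $\varphi_{j,l}$, put
\[
\Delta_i=\{\varphi_{j,l}\neq0\}\subset M,\qquad p_i=p_{j,l},\qquad r_i=\varrho_j .
\]
Item 1 follows from \eqref{eq:window}, since $|A|\geq a-1\geq2/r_i-1\geq1/r_i$. Item 3 follows from \eqref{eq:count}.

To prove item 2, observe that $M\cap B_X(p_i,r_i)$ is properly embedded in a simply connected ball. It is therefore two-sided, even if $M$ is not. Multiplying $\varphi_{j,l}$ by a unit normal over this ball gives a section of the normal bundle of $M$ on which $Q$ is negative. Thus $\Delta_i$ is unstable. These $k$ sections have disjoint supports, so $Q$ is negative definite on their span, and $k\leq\Ind(M)$.

\subsection{Proofs of items A and B}

The first inequality in item A follows from items 2 and 3.

Embed $X$ isometrically in some $\R^d$. As a submanifold of $\R^d$, the hypersurface $M$ has mean curvature vector bounded by $C$ and second fundamental form bounded by $Ca$. Apply Proposition~\ref{CLR} to the potential $\max\{q,0\}\leq Ca^2$, on the two-sided cover if necessary. This gives $\Ind(M)\leq CE$, and hence the second inequality in item A.

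By Proposition~\ref{ChL}, $M$ has a Morse function with at most $CE$ critical points. Item B now follows from item A and the Morse inequalities.

\subsection{Proof of item C}

Since $|A|^2\geq H^2/n$, the hypothesis gives $q\geq\kappa$. We now use Section~\ref{sec:thin} at a single scale, with a new parameter $c\in(0,c_0]$.

Given $T\geq2$, put $s=1/(2T)$ and $\varphi=\zeta(a/T)$. Here $\zeta$ is a fixed cutoff with values in $[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[3/2,\infty)$. Then $\varphi$ has compact support in $U=\{a<1/s\}$, and
\[
|\nabla\varphi|^2\leq CT^{2-n}a^{n-4}|\nabla A|^2,\qquad\left(s^2|\nabla A|^2+a^2\right)\varphi^2\leq a^{n-4}|\nabla A|^2+a^n .
\]
Proposition~\ref{thin} and Lemma~\ref{simons} imply
\[
\kappa\Vol(\{a\leq T,\ \rho<cs\})\leq C\,(T^{-1}+c)\,E .
\]
The rest of $M$ is controlled by Lemma~\ref{thick} and by Chebyshev's inequality:
\[
\Vol(\{a\leq T,\ \rho\geq cs\})\leq\frac{4T}{c}\Vol(X),\qquad\Vol(\{a>T\})\leq T^{-n}E .
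\]
Add the three estimates and use item A:
\[
\Vol(M)\leq C\,(1+\kappa^{-1})(T^{-1}+c)\,\big(\Ind(M)+\Vol(M)\big)+\frac{4T}{c}\Vol(X).
\]
For $T$ large and $c$ small, depending on $X$, $H_0$ and $\kappa$, the volume of $M$ on the right can be absorbed. Hence $\Vol(M)\leq C'(1+\Ind(M))$, and item C follows from items A and B.

Finally, if $M$ is two-sided then $Q(1)<0$, so $\Ind(M)\geq1$. This completes the proof of Theorem~\ref{main}. \qed

\section{An application to min-max hypersurfaces}\label{sec:minmax}

Suppose that the metric of $X$ is bumpy and that $3\leq n\leq5$. By theorems of Zhou~\cite{Zh} and of Marques and Neves~\cite{MN}, the $p$-th width $\omega_p$ of $X$ is the volume of a closed, embedded, two-sided minimal hypersurface $\Sigma_p$ of index $p$, possibly disconnected. By the estimate of Gromov and Guth~\cite{Gu}, $\omega_p\leq Cp^{1/(n+1)}$.

These volumes are unbounded, so estimates that require a volume bound do not determine how fast the topology of $\Sigma_p$ can grow. Applying items A and B to each component and adding, we obtain the following.

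\begin{corollary}
There is a constant $C=C(X)$ such that for every $p\geq1$ and every field $\mathbb F$,
\[
C^{-1}p\leq\int_{\Sigma_p}(1+|A|^n)\leq Cp,\qquad\sum_{i=0}^n b_i(\Sigma_p;\mathbb F)\leq Cp .
\]
\end{corollary}

\begin{remark}
{\rm The hypothesis $n\leq5$ enters only through the inequality $\frac{n(n-2)}{4(n-1)}<1$ in Lemma~\ref{simons}. For $n=6$ this constant equals $6/5$. For $n\geq7$ there is a local obstruction to item A: the smoothings of the Simons cone~\cite{HS} are stable and have Euclidean volume growth, but their total curvature is infinite.}
\end{remark}

\begin{question}\label{ques}
Do items A and B of Theorem~\ref{main} hold when $n=6$? Do they hold for two-sided immersions when $3\leq n\leq6$?
\end{question}

\section{Appendix: Quoted results}

The first statement is the Cwikel--Lieb--Rozenblum inequality. It follows from the Sobolev inequality of Michael and Simon~\cite{MS}, by the argument of Li and Yau~\cite{LY}; see also Levin and Solomyak~\cite{LS}. Its application to the index of minimal submanifolds is due to Cheng and Tysk~\cite{CT}.

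\begin{proposition}\label{CLR}
Let $M^n$, $n\geq3$, be a closed manifold immersed in $\R^d$ whose mean curvature vector has length at most $h$. For every continuous function $V\geq0$ on $M$, the operator $-\Delta-V$ has at most $C(n,h)\int_M(1+V)^{n/2}$ negative eigenvalues.
\end{proposition}

The second is due to Chern and Lashof~\cite{ChL}. The average number of critical points of a linear height function equals the normalized total absolute curvature, and almost every height function is Morse.

\begin{proposition}\label{ChL}
Let $M^n$ be a closed manifold immersed in $\R^d$, with second fundamental form $\mathrm{II}$. Some linear function restricts to a Morse function on $M$ with at most $C(n,d)\int_M|\mathrm{II}|^n$ critical points.
\end{proposition}

\end{document}
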